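\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\d{\,\mathrm d}
\def\id{\mathrm{id}}
\def\nG{\nabla_\Gamma}
\def\dG{\operatorname{div}_\Gamma}
\def\Hd{\mathcal H^d}
\def\sL{\mathscr L}
\def\sQ{\mathscr Q}
\def\sR{\mathscr R}

\begin{document}
\title[Dziuk's method through topological changes]{Convergence of Dziuk's method through topological changes for multiphase mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Dziuk's linearly implicit method with piecewise linear parametric finite elements converges for multiphase mean curvature flow in two and three space dimensions, on arbitrary time intervals and through all topological changes. Self-intersections of the discrete interface are removed by relabelling with winding numbers. For every initial partition of finite perimeter, a subsequence of the numerical solutions converges to an integral Brakke flow whose mean curvature transports the phases. For planar networks this holds whenever $h,\tau\to0$, with no relation between the two and no mesh regularity. For surfaces, each mesh must pass a residual test, which can always be met by refinement. Convergence of the energy is not assumed. A constrained variant of the method covers unequal surface tensions in every dimension.
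\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega_1(t),\dots,\Omega_N(t)$ be a partition of $\R^{d+1}$ into phases, and let $\Gamma(t)$ be the union of the interfaces between them. Multiphase mean curvature flow moves each interface with the velocity
\begin{equation}\label{eq:PDE}
v=H=\Delta_{\Gamma(t)}\id ,
\end{equation}
while the surface tensions balance at the junctions. This is the standard model of grain growth. For $d=1$ and $N=2$ it is curve-shortening flow.

Dziuk's method \cite{Dz91} discretizes the weak form of \eqref{eq:PDE} on a polyhedral approximation of $\Gamma(t)$. Error estimates were proved for closed curves in \cite{Dz94,Li20,YC21}, and for closed surfaces with elements of high degree in \cite{Li21,BL24}. Bai \cite{Bai26} recently obtained the optimal $L^2$ rate for a stabilized version with linear elements on curves, under the condition $\tau\simeq h^2$. The related Barrett--Garcke--N\"urnberg method is now known to converge for curves \cite{YLi26a,Rao26} and, with elements of degree at least six, for surfaces \cite{YLi26b}. Other convergent formulations are studied in \cite{KLL19} for closed surfaces and in \cite{PS21} for a network with one triple junction.

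Each of these results compares the numerical solution with a smooth solution, and so ends before the first singularity. For grain growth this is a severe restriction. Interfaces collapse and grains disappear throughout the evolution, and front-tracking codes \cite{Br92,LMMS11} are run through many such events. We know of no convergence proof for such a computation. There is no comparison principle, solutions need not be unique, and the meshes degenerate.

Global weak solutions were constructed by Kim and Tonegawa \cite{KT17} and by Stuvard and Tonegawa \cite{ST24}. Their scheme goes back to Brakke \cite{Br78} and alternates a smoothed curvature motion with a minimization over Lipschitz deformations. Laux and Otto \cite{LO16} proved convergence of the thresholding scheme under the assumption that the energies converge. More recently, Brakke flows have been obtained as limits of a vector-valued Allen--Cahn system \cite{LT26} and of two-phase minimizing movements \cite{DS26}. All these approximations are continuous in space.

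In this paper we prove that Dziuk's fully discrete method converges to the same kind of weak solution. Let $\Gamma^m$ be the polyhedral interface at time $t_m=m\tau$, junctions included, and let $S_h(\Gamma^m)$ be the space of continuous piecewise linear functions on it. The method finds $X^{m+1}\in S_h(\Gamma^m)^{d+1}$ such that
\begin{equation}\label{eq:Dziuk}
\int_{\Gamma^m}^h\frac{X^{m+1}-\id}{\tau}\cdot\xi_h
+\int_{\Gamma^m}\nabla_{\Gamma^m}X^{m+1}:\nabla_{\Gamma^m}\xi_h=0
\qquad\forall\,\xi_h\in S_h(\Gamma^m)^{d+1},
\end{equation}
where the superscript $h$ denotes mass lumping. No stabilization is added. The image $X^{m+1}(\Gamma^m)$ may intersect itself, and we turn it into a partition by giving each point the first label whose winding number is positive.

The paper makes three contributions.
\begin{enumerate}[label=(\roman*),leftmargin=2.2em]
\item For $d=1,2$ and any initial partition of finite perimeter, a subsequence of the numerical solutions converges, on any time interval, to an integral Brakke flow that transports the phases (Theorem~\ref{thm:main}). For $d=1$ nothing is required of the meshes and step sizes except $h,\tau\to0$. For $d=2$ the meshes must pass a computable residual test. Remeshing and surgery of small total cost are allowed.
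\item The proof rests on a localized energy inequality for \eqref{eq:Dziuk} (Proposition~\ref{prop:stab}). It uses no inverse inequality and no shape regularity. The dissipation of the implicit time discretization controls the defect in the first variation, and this is enough to make the limit integral.
\item With a Lipschitz constraint on the displacement, the same conclusion holds in every dimension and for all surface tensions that satisfy the triangle inequality.
\end{enumerate}

Several tools are borrowed. The notion of solution, and the idea of reading off the velocity of the phases from space-time tangent planes, come from \cite{ST24}, which builds on \cite{MR08}. The use of Fatou's lemma in Brakke's inequality follows Ilmanen \cite{Il94}. The integrality argument is a form of Allard's strong constancy lemma \cite{Al86,DDG18}. Lower density bounds by projection appear in \cite{DP26,DGPR26}. The convex function we use for that purpose is of the kind with which G\'asp\'ar \cite{Ga26} solved Laczkovich's problem, and we claim no novelty for it. Relabelling by winding numbers is familiar in geometry processing \cite{ZGZJ16}, and our residual test is a weighted form of the usual edge estimator \cite{Ve13}.

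Section~\ref{sec:prep} describes the methods and states the main theorem. Sections~\ref{sec:cons} and \ref{sec:stab} contain the consistency and stability estimates for one time step. Section~\ref{sec:comp} proves compactness at a fixed time, and Section~\ref{sec:conv} passes to the limit. The appendices construct the convex function and give examples of admissible postprocessing.

\section{Notation, geometric framework and the main result}\label{sec:prep}

\subsection{Partitions and their energy}

Put $n=d+1$. A \emph{partition} is a vector $\chi=(\chi_1,\dots,\chi_N)$ of indicator functions of sets $\Omega_i\subset\R^n$, with $\sum_i\chi_i=1$ and $\chi_i\in BV(\R^n)$ for $i<N$. Its \emph{interface} $\Gamma[\chi]$ is the union of the reduced boundaries $\partial^*\Omega_i$. The surface tensions satisfy
\[
\sigma_{ii}=0,\qquad \sigma_{ij}=\sigma_{ji}\ge1\quad(i\ne j),\qquad \sigma_{ij}\le\sigma_{il}+\sigma_{lj}.
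\]
We speak of \emph{equal tensions} if $\sigma_{ij}=1$ for $i\neq j$. Let $\Theta$ be the set of nonempty finite sums of the numbers $\sigma_{ij}$, $i\ne j$. It is closed and discrete, and $\Theta=\{1,2,\dots\}$ for equal tensions. The energy measure is
\[
\mu[\chi]=\sum_{i<j}\sigma_{ij}\,\Hd\llcorner(\partial^*\Omega_i\cap\partial^*\Omega_j).
\]
By the triangle inequality, $\mu[\chi]$ is the least measure that dominates $|\nabla\sum_j\sigma_{ij}\chi_j|$ for every $i$. Lower semicontinuity of the total variation therefore gives
\begin{equation}\label{eq:lsc}
\chi_k\to\chi\ \text{in }L^1_{\rm loc},\quad \mu[\chi_k]\rightharpoonup\mu
\quad\Longrightarrow\quad \mu[\chi]\le\mu .
\end{equation}
Weak convergence of measures is tested with $C_c$, and $\mu(\varphi)=\int\varphi\d\mu$. The norm $\|\cdot\|_{C^r}$ is the largest supremum norm of the derivatives of order at most $r$.

\subsection{Parametric finite elements and mass lumping}

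A partition is \emph{polyhedral} if it is constant on the cells of a finite arrangement of hyperplanes and $\Omega_1,\dots,\Omega_{N-1}$ are bounded. In that case we take $\Gamma=\Gamma[\chi]$ to be closed. A \emph{triangulation} is any finite simplicial complex with support $\Gamma$. Its $d$-simplices are denoted by $K$, and the nodal interpolation onto $S_h(\Gamma)$ by $I_h$. Functions in $S_h(\Gamma)$ are continuous across the junctions.

Let $P$ be the orthogonal projection onto the tangent plane. We write $P^\perp=I-P$, $\nG\xi=(D\xi)P$ and $\dG\xi=P:\nG\xi$. The norm of $L^2(\mu[\chi])$ is $\|\cdot\|$. Further, $\int_\Gamma^hf=\int_\Gamma I_hf$ and $\|f\|_h^2=\int_\Gamma^h|f|^2$. For piecewise linear $f$ and $p\ge1$,
\begin{equation}\label{eq:lump}
\int_K|f|^p\le\int_K^h|f|^p,\qquad \sum_K|K|\max_K|f|^2\le n\|f\|_h^2 .
\end{equation}

Let $J$ be the area element of a map $X=\id+u$ on $\Gamma$. The inequality of arithmetic and geometric means gives $J\le(1+s)^{d/2}$, where $s=\frac2d(\dG u+\frac12|\nG u|^2)$. Hence
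\begin{equation}\label{eq:Jac}
J\le1+\dG u+\frac a2|\nG u|^2 .
\end{equation}
For $d\le2$ this holds for every $u$ with $a=1$, by concavity. For $d\ge3$ it holds with a constant $a=a(d)\ge1$ whenever $|\nG u|\le\frac12$, by Taylor's formula. We fix these values of $a$.

\subsection{Dziuk's method with relabelling}\label{sec:A}

Let $d\in\{1,2\}$, let the tensions be equal, and let $\tau,h,\epsilon\in(0,1]$. Given a polyhedral partition $\chi^m$ with interface $\Gamma^m$, one step of \emph{Method A} consists of three operations.

\smallskip\noindent\emph{Solve.} Take any triangulation of $\Gamma^m$ with elements of diameter at most $h$. Solve the positive definite system \eqref{eq:Dziuk}, and put $u^m=X^{m+1}-\id$ and $v^m=u^m/\tau$.

If $d=2$, the solution must pass the following test. For an edge $E$, let $K_E$ be a largest triangle containing $E$, and let $j_E=\sum_{K\supset E}\partial_{\nu_K}X^{m+1}$ be the sum of the outer conormal derivatives. With $w_E=\min\{1,\tau+|E|^2+\max_E|u^m|^2\}$, we require
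\begin{equation}\label{eq:test}
\eta^2:=\sum_Ew_E\frac{|E|^4}{|K_E|}\,|j_E|^2\le\epsilon^2\tau .
\end{equation}
If the test fails, refine and solve again. Lemma~\ref{lem:term} shows that uniform refinement always succeeds.

\smallskip\noindent\emph{Relabel.} For $i<N$ and $y\notin X^{m+1}(\Gamma^m)$, let $W_i(y)$ be the winding number about $y$ of the oriented cycle $X^{m+1}(\partial\Omega_i^m)$. Put $W_N=1-\sum_{i<N}W_i$. Give $y$ the smallest label $i$ with $W_i(y)\ge1$. This defines a polyhedral partition $\tilde\chi^{m+1}$.

\smallskip\noindent\emph{Postprocess (optional).} Replace $\tilde\chi^{m+1}$ by any polyhedral partition $\chi^{m+1}$. The \emph{cost} of doing so is
\begin{equation}\label{eq:cost}
c^m=\|\chi^{m+1}-\tilde\chi^{m+1}\|_{L^1}
+\sup_{0\le\varphi\le1,\ {\rm Lip}\,\varphi\le1}\big(\mu[\chi^{m+1}](\varphi)-\mu[\tilde\chi^{m+1}](\varphi)\big).
\end{equation}
One may always take $\chi^{m+1}=\tilde\chi^{m+1}$, at no cost. Appendix~\ref{app:post} gives other choices.

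\smallskip
The winding numbers are locally constant off $X^{m+1}(\Gamma^m)$, so this set contains the new interface. By the area formula,
\begin{equation}\label{eq:push}
\mu[\tilde\chi^{m+1}](\varphi)\le\int\varphi(X^{m+1})\,J\d\mu[\chi^m]\qquad\text{for }\varphi\ge0 .
\end{equation}
By homotopy invariance of the winding numbers,
\begin{equation}\label{eq:swept}
\tilde\chi^{m+1}=\chi^m\quad\text{outside}\quad Z^m=\{x+su^m(x):x\in\Gamma^m,\ 0\le s\le1\}.
\end{equation}

\subsection{A constrained method for unequal tensions}\label{sec:B}

Relabelling can increase the energy if the tensions are unequal. \emph{Method B} avoids it by keeping the displacement injective. Here $d\ge1$ and $\sigma$ are arbitrary, $\tau,\epsilon\in(0,1]$, and we set $h=\tau$. Write $\mu^m=\mu[\chi^m]$. Let
\[
b^m=\sum_E\mathcal H^{d-1}(E)\Big|\sum_{K\supset E}\sigma_K\nu_K\Big|,
\]
where $E$ runs over the $(d-1)$-faces of a triangulation of $\Gamma^m$, $\sigma_K$ is the tension on $K$, and $\nu_K$ is the outer conormal. By the divergence theorem, $|\int\operatorname{div}_{\Gamma^m}\xi\d\mu^m|\le b^m\sup|\xi|$.

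Cover $\Gamma^m$ by a box made of cubes of side $h_m\le\min\{\tau,\epsilon/b^m\}$, and divide the cubes into Kuhn simplices. Let $\mathcal K$ be the set of continuous piecewise linear vector fields $w$ on this grid with $|w|\le\sqrt\tau$ and $|Dw|\le\frac12$. Let $u^m$ minimize
\[
\int\Big(\frac{|w|^2}{2\tau}+\operatorname{div}_{\Gamma^m}w+\frac a2|\nabla_{\Gamma^m}w|^2\Big)\d\mu^m
\qquad\text{over }w\in\mathcal K .
\]
This is a finite-dimensional convex problem. For $d\le2$ the functional is that of Dziuk's method, weighted by the tensions and without lumping.

Extend $u^m$ to $\R^n$ by composing with the nearest-point projection onto the box. Then $\id+su^m$ is a piecewise affine homeomorphism of $\R^n$ for $0\le s\le1$. Put $X^{m+1}=\id+u^m$, $v^m=u^m/\tau$ and $\tilde\chi^{m+1}=\chi^m\circ(X^{m+1})^{-1}$. Both \eqref{eq:push} and \eqref{eq:swept} hold. Postprocessing is allowed as before.

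\subsection{Weak solutions}

A rectifiable measure $\mu$ has \emph{mean curvature} $H$ if $\int P:D\xi\d\mu=-\int H\cdot\xi\d\mu$ for all $\xi\in C_c^1(\R^n;\R^n)$. Here $P$ projects onto the approximate tangent plane. We write $H^\perp=P^\perp H$.

\begin{definition}\label{def:sol}
Partitions $\chi(t)$ and finite measures $\mu_t$, $0\le t\le T$, form a \emph{varifold--BV solution} with initial value $\chi^0$ if the following hold.
\begin{enumerate}[label=(\alph*),leftmargin=2.2em]
\item $\chi\in C([0,T];L^1_{\rm loc})$, $\chi(0)=\chi^0$, $\mu_0=\mu[\chi^0]$, and $\mu[\chi(t)]\le\mu_t$ for all $t$.
\item For a.e.\ $t$, the measure $\mu_t$ is $d$-rectifiable with density in $\Theta$, its density is at least $2$ at $\mu_t$-a.e.\ point outside $\Gamma[\chi(t)]$, and it has mean curvature $H(\cdot,t)$. For all $s\in[0,T]$,
\begin{equation}\label{eq:energy}
\mu_s(\R^n)+\int_0^s\!\!\int|H|^2\d\mu_t\d t\le\mu_0(\R^n).
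\end{equation}
\item For all $0\le s_1<s_2\le T$ and $0\le\varphi\in C_c^1(\R^n\times[0,T])$,
\begin{equation}\label{eq:Brakke}
\mu_t(\varphi(\cdot,t))\Big|_{t=s_1}^{t=s_2}\le\int_{s_1}^{s_2}\!\!\int\big(\partial_t\varphi+H^\perp\cdot\nabla\varphi-\varphi|H|^2\big)\d\mu_t\d t .
\end{equation}
\item $\partial_t\chi_i+H\cdot\nabla\chi_i=0$ in the sense of distributions on $\R^n\times(0,T)$, for every $i$.
\end{enumerate}
\end{definition}

For equal tensions the density is an integer, and then $H^\perp=H$ by Brakke's perpendicularity theorem \cite[5.8]{Br78}. So $(\mu_t)$ is an integral Brakke flow, and this is the notion of solution of \cite{ST24} and \cite[Definition 18]{FHLS}. Condition (d) rules out the sudden vanishing of interfaces that Brakke's inequality alone permits.

\subsection{The main theorem}

Fix any $T>0$. For a run of either method and $t_m\le t<t_{m+1}$, we set $\chi_k(t)=\chi^m$, $\mu_k(t)=\mu[\chi^m]$ and $v_k(t)=v^m$. The index $k$ numbers the runs.

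\begin{theorem}[Convergence through topological changes]\label{thm:main}
Let $\chi^0$ be a partition. Consider a sequence of runs of Method A (with $d\le2$ and equal tensions) or of Method B (with any $d$ and any tensions). Assume that, as $k\to\infty$,
\[
\tau,\ h,\ \epsilon\to0,\qquad \sum_{t_m\le T}c^m\to0,\qquad
\chi_k(0)\to\chi^0\ \text{in }L^1,\qquad \mu_k(0)(\R^n)\to\mu[\chi^0](\R^n).
\]
Then there are a subsequence and a varifold--BV solution $(\chi,\mu)$ on $[0,T]$ with initial value $\chi^0$ such that
\begin{align*}
&\chi_k(t)\to\chi(t)\ \text{in }L^1_{\rm loc}(\R^n)&&\text{uniformly in }t\in[0,T],\\
&\mu_k(t)\rightharpoonup\mu_t,\quad \mu_k(t)(\R^n)\to\mu_t(\R^n)&&\text{for every }t\in[0,T],\\
&v_k\,\mu_k(t)\d t\rightharpoonup H\,\mu_t\d t&&\text{on }\R^n\times(0,T).
\end{align*}
\end{theorem}

Polyhedral initial approximations of the required kind always exist; see \cite{BCG17}.

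\begin{corollary}\label{cor}
Let the tensions be equal.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.2em]
\item Let $d=1$, and suppose that $\chi^0$ evolves on $[0,T]$ as a smooth network $\bar\chi$ with $120^\circ$ triple junctions, in the sense of \cite[Definition 16]{FHLS}. Then the whole sequence converges to $\bar\chi$, and the lengths converge uniformly in time.
\item Suppose that $(4\pi s)^{-d/2}\int e^{-|y-x|^2/4s}\d\mu[\chi^0](y)<2$ for all $x\in\R^n$ and $0<s\le T$. Then $\mu_t=\mu[\chi(t)]$ for a.e.\ $t\in[0,T]$. At these times the discrete areas converge to the area of the limit partition.
\end{enumerate}
\end{corollary}

As observed in \cite{ST24}, a density condition of this kind holds for a short time for clusters with triple lines and tetrahedral points.

\begin{remark}\label{rem}
Weak solutions are not unique in general. The theorem therefore gives subsequential convergence without a rate, and the solution selected may depend on the postprocessing. Outside the cases of Corollary~\ref{cor} we do not exclude multiple sheets in the limit, nor stationary junctions that are unstable.

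The test \eqref{eq:test} is mild on good meshes. If the mesh is shape regular, $j_E=O(h)$ and $u^m=O(\tau)$, then $\eta^2=O(h^2(\tau+h^2))$. In the plane the number of elements can be kept polynomial in $1/\tau$ and $1/h$ (Appendix~\ref{app:post}). We prove no such bound for surfaces or for Method B.
\end{remark}

\section{Consistency analysis}\label{sec:cons}

In this section and the next we consider one step and omit the index $m$. Constants $C$ depend only on $d$ and on an upper bound for $\mu(\R^n)$, unless stated otherwise.

\subsection{Definition of the consistency errors}

Define
\[
\sL(\xi)=\int\big(v\cdot\xi+(P+a\nG u):\nG\xi\big)\d\mu,\qquad
\sQ=\int\min\{|u|,1\}\,|\nG u|^2\d\mu .
\]
The dissipation of the step is
\[
D=\tau\|v\|_h^2+\tfrac12\|\nG u\|^2\quad\text{(Method A)},\qquad
D=\tau\|v\|^2+\tfrac a2\|\nG u\|^2+G\quad\text{(Method B)},
\]
where $G=-\sL(u)$. In Method B the minimizer satisfies $\sL(w-u)\ge0$ for all $w\in\mathcal K$. Since $\mathcal K$ is symmetric and contains $0$,
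\begin{equation}\label{eq:VI}
G\ge0,\qquad |\sL(w)|\le G\quad\forall\,w\in\mathcal K .
\end{equation}
For both methods we therefore have
\begin{equation}\label{eq:elem}
\tau\|v\|^2\le D,\qquad \|u\|^2\le\tau D,\qquad \|\nG u\|^2\le2D,\qquad \|u\|\,\|\nG u\|\le2\sqrt\tau D .
\end{equation}
We also use $\sqrt{\tau D}\le\tau+D$, and we put $\gamma=\sqrt\tau+h+\epsilon$.

\begin{lemma}\label{lem:cons}
Let $\|\xi\|_{C^1}\le1$, $\varphi\ge0$ and $\|\varphi\|_{C^2}\le1$. For both methods, each of the quantities
\[
\tau\Big|\int(\dG\xi+v\cdot\xi)\d\mu\Big|,\qquad \sL(\varphi u),\qquad \sQ
\]
is bounded from above by $C\gamma(\tau+D)$.
\end{lemma}

\subsection{Estimates for Method A}

Let $\xi$ be any continuous field on $\Gamma$ that is $C^1$ on each element. Test \eqref{eq:Dziuk} with $I_h\xi$ and integrate by parts on each element. This gives
\begin{equation}\label{eq:res}
\int_\Gamma^hv\cdot\xi+\int_\Gamma\nG X:\nG\xi=\sR(\xi):=\sum_E\int_Ej_E\cdot(\xi-I_h\xi).
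\end{equation}
For $d=1$ the faces $E$ are nodes, so $\sR=0$. For $d=2$, the Cauchy--Schwarz inequality and \eqref{eq:test} give
\begin{equation}\label{eq:resCS}
|\sR(\xi)|\le\epsilon\sqrt\tau\,\Big(\sum_E\frac{|K_E|}{w_E|E|^2}\max_E|\xi-I_h\xi|^2\Big)^{1/2}.
\end{equation}
Only interpolation along edges enters, so the shape of the triangles plays no role. Each triangle occurs as $K_E$ at most three times.

\emph{The first variation.} If $\|\xi\|_{C^1}\le1$, then $|\xi-I_h\xi|\le C|E|$ on $E$. Since $w_E\ge\tau$, we get $|\sR(\xi)|\le C\epsilon$. Lumping is exact when $\xi$ is constant on an element, so $|\int v\cdot\xi-\int^hv\cdot\xi|\le Ch\|v\|_h$. As $\nG X=P+\nG u$, identity \eqref{eq:res} yields
\[
\Big|\int(\dG\xi+v\cdot\xi)\d\mu\Big|\le C\big(\epsilon+h\|v\|_h+\|\nG u\|\big).
\]
Multiplication by $\tau$ gives the first bound.

\emph{The weighted test function.} Since $u$ is affine on $E$,
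\[
\max_E|\varphi u-I_h(\varphi u)|\le C|E|^2\max_{K_E}\big(|u|+|\nG u|\big).
\]
With $w_E\ge|E|^2$ and \eqref{eq:lump} we obtain $|\sR(\varphi u)|\le C\epsilon\sqrt{\tau D}$. On each element, \eqref{eq:lump} also gives
\[
\int_K\varphi|v|^2\le(\min_K\varphi+h)\int_K^h|v|^2\le\int_K^h\varphi|v|^2+h\int_K^h|v|^2 .
\]
Hence $\sL(\varphi u)\le\sR(\varphi u)+hD\le C\gamma(\tau+D)$.

\emph{The cubic term.} Let $\beta(z)=|z|z/(1+|z|)$. The matrix $D\beta(z)$ is symmetric, with eigenvalues between $\frac12\min\{|z|,1\}$ and $2\min\{|z|,1\}$. Thus
\[
\max_E|\beta(u)-I_h\beta(u)|\le C|E|\min\{1,\max_E|u|\}\max_{K_E}|\nG u| .
\]
Since $w_E\ge\min\{1,\max_E|u|\}^2$, we get $|\sR(\beta(u))|\le C\epsilon\sqrt{\tau D}$. Take $\xi=\beta(u)$ in \eqref{eq:res}. The lumped term is nonnegative, and so
\[
\tfrac12\sQ\le\int\nG u:\nG\beta(u)\le|\sR(\beta(u))|+C\|u\|\,\|\nG u\|\le C\gamma(\tau+D).
\]
This proves Lemma~\ref{lem:cons} for Method A.\qed

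\subsection{Estimates for Method B}

Here $I_h$ is the nodal interpolation on the grid of side $h_m$. The bound $\sQ\le2\sqrt\tau D$ follows from $|u|\le\sqrt\tau$.

If $\|\xi\|_{C^1}\le1$, then $c\sqrt\tau I_h\xi\in\mathcal K$ for some $c=c(d)>0$. By \eqref{eq:VI}, $|\sL(I_h\xi)|\le CG/\sqrt\tau$. Moreover $|\xi-I_h\xi|\le Ch_m$ and $|DI_h\xi|\le C$. Hence
\[
\Big|\int(\dG\xi+v\cdot\xi)\d\mu\Big|\le C\big(G/\sqrt\tau+\|\nG u\|+h_mb^m+h_m\|v\|\big).
\]
Since $h_mb^m\le\epsilon$ and $h_m\le\tau$, the first bound follows.

Next let $w=I_h((1-\varphi)u)$. Then $|w|\le\sqrt\tau$. On a grid simplex with vertex $p$ we have
\[
w=(1-\varphi(p))u-I_h\big((\varphi-\varphi(p))u\big),
\]
so $|Dw|\le\frac12+C\sqrt\tau$. Thus $w/(1+C\sqrt\tau)\in\mathcal K$, with a larger $C$, and \eqref{eq:VI} gives
\[
\sL(I_h(\varphi u))=-G-\sL(w)\le C\sqrt\tau\,G .
\]
The remainder $z=\varphi u-I_h(\varphi u)$ satisfies $|z|\le Ch_m^2$ and $|Dz|\le Ch_m$. Therefore
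\[
|\sL(z)|\le C\big(h_m^2\|v\|+h_m^2b^m+h_m\|\nG u\|\big)\le C\gamma(\tau+D).
\]
This proves Lemma~\ref{lem:cons} for Method B.\qed

\subsection{Termination of the refinement}

\begin{lemma}\label{lem:term}
Let $d=2$, and fix $\Gamma$, $\tau$ and a triangulation. If every triangle is repeatedly divided into four similar ones, then $\eta\to0$.
\end{lemma}

\begin{proof}
In this proof, constants may depend on $\tau$ and on the first triangulation. The refined meshes are then shape regular and quasi-uniform. Let $h_l$ be the mesh size and $u_l$ the solution after $l$ refinements. Testing \eqref{eq:Dziuk} with $u_l$ shows that $u_l$ is bounded in the norm $(\|\cdot\|^2+\|\nG\cdot\|^2)^{1/2}$.

Let $\bar u_l$ solve the same problem without lumping. These are Galerkin solutions of one coercive problem in nested spaces, so they form a Cauchy sequence in that norm. The lumping error for two finite element functions $f,g$ is at most $Ch_l^2\|\nG f\|\|\nG g\|$. Hence $u_l-\bar u_l\to0$, and $\|\nG(u_{l+1}-u_l)\|\to0$.

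Put $\bar\eta^2=\sum_E|E|^2|j_E|^2$ on mesh $l$, so that $\eta\le C\bar\eta$. Let $\xi$ be the finite element function on mesh $l+1$ that vanishes at the old vertices and equals $|E|j_E$ at the midpoint of $E$. Then $\|\nG\xi\|\le C\bar\eta$ and $\|\xi\|_h\le Ch_l\bar\eta$. Integration by parts and the equation on mesh $l+1$ give
\[
\tfrac12\bar\eta^2=\int_\Gamma(P+\nG u_l):\nG\xi
=\int_\Gamma\nG(u_l-u_{l+1}):\nG\xi-\frac1\tau\int_\Gamma^hu_{l+1}\cdot\xi .
\]
Therefore $\bar\eta\le C(\|\nG(u_{l+1}-u_l)\|+h_l)\to0$.
\end{proof}

\section{Stability analysis}\label{sec:stab}

Write $\mu^m=\mu[\chi^m]$ and $r^m=\gamma(\tau+D^m)+c^m$.

\begin{proposition}\label{prop:stab}
Both methods satisfy
\begin{equation}\label{eq:S1}
\mu^{m+1}(\R^n)+D^m\le\mu^m(\R^n)+c^m .
\end{equation}
For every $\varphi\ge0$ with $\|\varphi\|_{C^2}<\infty$,
\begin{equation}\label{eq:S2}
\mu^{m+1}(\varphi)-\mu^m(\varphi)\le\tau\int\big(v^m\cdot P^\perp\nabla\varphi-\varphi|v^m|^2\big)\d\mu^m+C\|\varphi\|_{C^2}\,r^m .
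\end{equation}
For every Lipschitz function $\zeta\ge0$ supported in a ball of radius $R$, and every $i$,
\begin{equation}\label{eq:S3}
\int\zeta\,|\chi_i^{m+1}-\chi_i^m|\d x\le C\tau\int\zeta|v^m|\d\mu^m+C(1+R)\|\zeta\|_{W^{1,\infty}}\,r^m .
\end{equation}
\end{proposition}

By \eqref{eq:cost}, postprocessing contributes only the terms in $c^m$. It suffices to prove the three estimates with $\tilde\chi^{m+1}$ in place of $\chi^{m+1}$. Put $q=\dG u+\frac a2|\nG u|^2$, so that $J\le1+q$ by \eqref{eq:Jac}.

\subsection{The energy estimate}

We have $\int q\d\mu=-D$. For Method A this follows by testing \eqref{eq:Dziuk} with $u$, and for Method B from the definition of $G$. Now \eqref{eq:push} with $\varphi=1$ gives \eqref{eq:S1}.

\subsection{The localized energy estimate}

Assume $\|\varphi\|_{C^2}\le1$. We have
\[
\varphi(X)J\le\varphi(X)+\varphi q+(\varphi(X)-\varphi)q .
\]
The first term is at most $\varphi+u\cdot\nabla\varphi+C|u|^2$. Since $|\varphi(X)-\varphi|\le\min\{|u|,1\}$, the integral of the third term is at most $C(\|u\|\|\nG u\|+\sQ)$. For the second term, use $\nG(\varphi u)=\varphi\nG u+u\otimes P\nabla\varphi$ to get
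\begin{align*}
\int\varphi q\d\mu&\le\int\varphi\,(P+a\nG u):\nG u\d\mu\\
&\le\sL(\varphi u)-\tau\int\varphi|v|^2\d\mu-\int u\cdot P\nabla\varphi\d\mu+C\|u\|\,\|\nG u\| .
\end{align*}
Add the three contributions and use \eqref{eq:elem}:
\[
\int\varphi(X)J\d\mu-\mu(\varphi)\le\tau\int\big(v\cdot P^\perp\nabla\varphi-\varphi|v|^2\big)\d\mu+\sL(\varphi u)+C(\sqrt\tau D+\sQ).
\]
Together with \eqref{eq:push} and Lemma~\ref{lem:cons}, this is \eqref{eq:S2}.

\subsection{The displacement estimate}

The map $(s,x)\mapsto x+su(x)$ on $[0,1]\times\Gamma$ has Jacobian at most $|u|(1+|\nG u|)^d$. For both methods this is at most $C|u|(1+|\nG u|^2)$. By \eqref{eq:swept} and the area formula,
\[
\int\zeta|\tilde\chi_i-\chi_i|\d x\le C\int\!\!\int_0^1\zeta(x+su)\,|u|\,(1+|\nG u|^2)\d s\d\mu .
\]
The inner integral $\int_0^1\zeta(x+su)|u|\d s$ is at most $\zeta(x)|u|+{\rm Lip}(\zeta)|u|^2$. It is also at most $\|\zeta\|_\infty\min\{|u|,2R\}$, because a segment meets the support of $\zeta$ in length at most $2R$. Use the first bound for the term $1$ and the second for the term $|\nG u|^2$. The right-hand side is then at most
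\[
C\tau\int\zeta|v|\d\mu+C(1+R)\|\zeta\|_{W^{1,\infty}}(\|u\|^2+\sQ).
\]
By \eqref{eq:elem} and Lemma~\ref{lem:cons}, this gives \eqref{eq:S3} and completes the proof of Proposition~\ref{prop:stab}.\qed

\section{Compactness analysis}\label{sec:comp}

Our estimates do not bound the first variation of $\Gamma^m$ as a measure, so Allard's compactness theorem does not apply. We show that a defect which is small in the dual of $C^1$ does no harm. The \emph{varifold} of a rectifiable measure $\mu$ is the image of $\mu$ under $x\mapsto(x,P(x))$.

\begin{proposition}\label{prop:comp}
Let $\chi_k$ be polyhedral partitions with $\chi_k\to\chi$ in $L^1_{\rm loc}$ and $\mu_k=\mu[\chi_k]\rightharpoonup\mu$. Suppose that $\mu_k(\R^n)+\int|v_k|^2\d\mu_k$ is bounded and that, with $\delta_k\to0$,
\begin{equation}\label{eq:defect}
\Big|\int(P_k:D\xi+v_k\cdot\xi)\d\mu_k\Big|\le\delta_k\|\xi\|_{C^1}\qquad\forall\,\xi\in C_c^1(\R^n;\R^n).
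\end{equation}
Then $\mu$ is rectifiable with density in $\Theta$, and its density is at least $2$ at $\mu$-a.e.\ point outside $\Gamma[\chi]$. The varifolds of $\mu_k$ converge to that of $\mu$. The measure $\mu$ has mean curvature $H$ with $\int|H|^2\d\mu\le\liminf\int|v_k|^2\d\mu_k$. For $0\le\varphi\in C_c^1(\R^n)$,
\begin{equation}\label{eq:usc}
\limsup_{k\to\infty}\int\big(v_k\cdot P_k^\perp\nabla\varphi-\varphi|v_k|^2\big)\d\mu_k\le\int\big(H^\perp\cdot\nabla\varphi-\varphi|H|^2\big)\d\mu .
\end{equation}
\end{proposition}

The proof uses the following lemma, which is proved in Appendix~\ref{app:convex}.

\begin{lemma}\label{lem:convex}
Let $S\subset\R^d$ be a bounded Borel set with the same measure as a ball of radius $\rho>0$. There is a convex function $\psi\in C^{1,1}(\R^d)$ with $|\nabla\psi|\le\rho$, $0\le D^2\psi\le I$, and $\Delta\psi\ge1$ a.e.\ on $S$.
\end{lemma}

The limits in Proposition~\ref{prop:comp} are determined by $\mu$, so we may pass to subsequences. We assume that the varifolds converge to a varifold $V$ with weight $\mu$, and that $v_k\mu_k\rightharpoonup H\mu$ and $|v_k|\mu_k\rightharpoonup g\mu$. By the Cauchy--Schwarz inequality, $H,g\in L^2(\mu)$ and $\int\varphi|H|^2\d\mu\le\liminf\int\varphi|v_k|^2\d\mu_k$ for bounded continuous $\varphi\ge0$. By \eqref{eq:defect}, the first variation of $V$ is $-H\mu$.

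\subsection{Rectifiability}

Fix an open ball $B_r=B_r(x)$ with $\mu(B_r)>0$. Let $\nu$ denote a unit normal of $\Gamma[\chi_k]$. For large $k$ there is a coordinate vector $e$ such that the set
\[
\Gamma'=\Gamma[\chi_k]\cap B_r\cap\{(\nu\cdot e)^2\ge1/n\}
\]
has $\mu_k(\Gamma')\ge\mu_k(B_r)/n>0$. Let $\pi$ be the projection onto $e^\perp$. Apply Lemma~\ref{lem:convex} to $S=\pi(\Gamma')$. Its radius satisfies $\rho_k\le C\mu_k(B_r)^{1/d}$.

Let $\psi_s$ be a mollification of $\psi$, and put $\Psi=\psi_s\circ\pi$. Since $\Psi$ is convex, $P_k:D^2\Psi\ge0$ everywhere. For $z\perp e$ we have $|P_kz|^2\ge(\nu\cdot e)^2|z|^2$. Hence $P_k:D^2\Psi\ge\frac1n\Delta\psi_s\circ\pi$ on $\Gamma'$.

Test \eqref{eq:defect} with $\zeta\nabla\Psi$, where $\zeta$ is a cutoff between $B_r$ and $B_{2r}$. The $C^1$ norm of this field is bounded independently of $s$ and $k$. Preimages in $\Gamma'$ of null sets under $\pi$ are $\mu_k$-null. We may therefore let $s\to0$ by Fatou's lemma, and obtain
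\[
n^{-2}\mu_k(B_r)\le C\rho_k\int_{B_{2r}}(r^{-1}+|v_k|)\d\mu_k+C_r\delta_k .
\]
In the limit,
\begin{equation}\label{eq:MS}
\mu(B_r)\le C\mu(\bar B_r)^{1/d}\int_{\bar B_{2r}}(r^{-1}+g)\d\mu .
\end{equation}

At $\mu$-a.e.\ point $x$, the averages of $g$ over $\bar B_r(x)$ are bounded as $r\to0$, and $\liminf_{r\to0}r^{-n}\mu(\bar B_r(x))>0$. The second property gives arbitrarily small $r$ with $\mu(\bar B_{2r})\le4^{n+1}\mu(\bar B_{r/2})$. For these radii, \eqref{eq:MS} implies $\mu(\bar B_r)\ge cr^d$. Thus $\mu$ has positive upper $d$-density almost everywhere.

Allard's rectifiability theorem \cite[5.5(1)]{Al72} states that a varifold with locally bounded first variation and almost everywhere positive upper density is rectifiable. Hence $\mu$ is rectifiable and $V$ is its varifold.

\subsection{The density of the limit}

Let $x_0$ be a point where the blow-ups of $V$ converge to a plane with multiplicity $\theta>0$, and where the averages of $g$ are bounded. This holds $\mu$-almost everywhere. Use coordinates $(y,z)\in\R^d\times\R$ in which the plane is $\{z=0\}$, and let $P_0$ be the projection onto it.

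Dilate $\chi_k$ about $x_0$ by the factor $1/r$, where $r\le1$. By \eqref{eq:defect}, the first variation of the dilated varifold on a field $\xi\in C_c^1(B_3;\R^n)$ is at most
\[
\Big(r^{1-d}\int_{\bar B_{3r}(x_0)}|v_k|\d\mu_k+r^{-d}\delta_k\Big)\|\xi\|_{C^1}.
\]
The upper limit of the bracket as $k\to\infty$ is $O(r)$. A diagonal argument gives polyhedral partitions $\hat\chi_l$ whose varifolds converge to the plane with multiplicity $\theta$, and which satisfy
\begin{equation}\label{eq:blow}
\Big|\int\hat P_l:D\xi\d\hat\mu_l\Big|\le o(1)\|\xi\|_{C^1}\qquad\forall\,\xi\in C_c^1(B_3;\R^n).
\end{equation}

Let $U_r$ be the ball of radius $r$ about the origin in $\R^d$. For a.e.\ $y\in U_2$, let $\theta_l(y)$ be the sum of the tensions at the points where $\{y\}\times(-1,1)$ crosses $\Gamma[\hat\chi_l]$. Then $\theta_l(y)\in\Theta\cup\{0\}$. The area formula gives
\[
\int\theta_lf\d y=\int_{\{|z|<1\}}f(y)\,|\nu\cdot e_n|\d\hat\mu_l\qquad\forall\,f\in C_c(U_2).
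\]
In particular, $\theta_l\to\theta$ in the sense of distributions.

For $\phi\in C_c^1(U_2;\R^d)$, take $\xi=\zeta(z)(\phi(y),0)$ in \eqref{eq:blow}, where $\zeta\in C_c^1(-1,1)$ equals $1$ on $[-\frac12,\frac12]$. On $U_2\times(-1,1)$,
\[
\big|\hat P_l:D\xi-|\nu\cdot e_n|\operatorname{div}\phi\big|\le C\|\phi\|_{C^1}\big(|\hat P_l-P_0|+1_{\{|z|\ge1/2\}}\big).
\]
The integral of the last bracket against $\hat\mu_l$ over this cylinder tends to zero. Hence $|\int\theta_l\operatorname{div}\phi\d y|\le o(1)\|D\phi\|_\infty$. By the Hahn--Banach theorem there are matrix-valued measures $M_l$ on $U_2$ with $|M_l|(U_2)\to0$ and $\int\theta_l\operatorname{div}\phi\d y=\int D\phi:\mathrm dM_l$. Taking $\phi$ to be a gradient gives
\[
\Delta\theta_l=\operatorname{div}\operatorname{div}M_l\qquad\text{in }U_2 .
\]

Let $F_l=\operatorname{div}\operatorname{div}(\mathcal E*M_l)$, where $\mathcal E$ is the fundamental solution of the Laplacian. Then $F_l\to0$ in distributions. The distribution $f_l=\theta_l-F_l$ is harmonic in $U_2$ and tends to $\theta$, so it does so uniformly on $U_1$. The operator $M\mapsto\operatorname{div}\operatorname{div}(\mathcal E*M)$ is of weak type $(1,1)$ by the Calder\'on--Zygmund theorem \cite[Chapter II]{St70}; for $d=1$ it is the identity. Apply this to mollifications of $M_l$ and let the mollification parameter tend to zero. We obtain
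\[
|\{y\in U_1:|\theta_l-f_l|>\lambda\}|\le C\lambda^{-1}|M_l|(U_2)\qquad\forall\,\lambda>0 .
\]
Thus $\theta_l\to\theta$ in measure on $U_1$. Since $\Theta\cup\{0\}$ is closed and $\theta>0$, we conclude that $\theta\in\Theta$.

Now let $x_0\notin\Gamma[\chi]$. Up to an $\Hd$-null set of such points, one phase $\Omega_i$ has density one at $x_0$ \cite[Theorem 4.17]{AFP}. We can then choose the diagonal sequence so that $\hat\chi_{l,i}\to1$ in $L^1_{\rm loc}$. For $y\in U_1$ outside a set of measure $o(1)$, the segment $\{y\}\times(-1,1)$ has no crossing with $|z|\ge\frac12$ and has the label $i$ at both ends. It therefore has no crossing or at least two. Hence $\theta_l(y)\in\{0\}\cup[2,\infty)$ for these $y$, and $\theta\ge2$.

\subsection{Convergence of the transport term}

It remains to prove \eqref{eq:usc}. For $\xi\in C_c(\R^n;\R^n)$, convergence of the varifolds gives
\[
\int|P_k^\perp\nabla\varphi-\xi|^2\d\mu_k\to\int|P^\perp\nabla\varphi-\xi|^2\d\mu .
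\]
We can choose $\xi$ to make the right-hand side arbitrarily small. Since $\int v_k\cdot\xi\d\mu_k\to\int H\cdot\xi\d\mu$ and $\int|v_k|^2\d\mu_k$ is bounded, it follows that $\int v_k\cdot P_k^\perp\nabla\varphi\d\mu_k\to\int H^\perp\cdot\nabla\varphi\d\mu$. Lower semicontinuity of the quadratic term completes the proof of Proposition~\ref{prop:comp}.\qed

\section{Convergence analysis}\label{sec:conv}

We now prove Theorem~\ref{thm:main}. Sums over $m$ run over $t_m\le T$, and subsequences are not relabelled. By \eqref{eq:S1} there is $L$, independent of $k$, with $\mu^m(\R^n)\le L$ and $\sum_mD^m\le L$. So the constants of Sections~\ref{sec:cons} and \ref{sec:stab} are uniform, and
\begin{equation}\label{eq:sums}
\sum_mr^m\le\gamma(T+1+L)+\sum_mc^m\to0,\qquad
\int_0^TA_k(t)\d t\le L,
\end{equation}
where $A_k(t)=\int|v_k(t)|^2\d\mu_k(t)$.

\subsection{Limits of the phases and of the energy measures}

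By \eqref{eq:S3} and \eqref{eq:sums},
\[
\|\chi_k(t)-\chi_k(s)\|_{L^1(B_R)}\le C(|t-s|+\tau)^{1/2}+o(1),
\]
uniformly in $s$ and $t$. The perimeters are bounded. Compactness in $BV$ and the Arzel\`a--Ascoli argument give a subsequence that converges in $L^1_{\rm loc}$, uniformly in $t$, to some $\chi\in C([0,T];L^1_{\rm loc})$.

Let $\alpha_k(t)=\sum_{t_{m+1}\le t}(\tau\|v^m\|+r^m)$. These functions satisfy the same estimate in time, so a subsequence converges uniformly. For $0\le\varphi\in C_c^2$, estimate \eqref{eq:S2} shows that $\mu_k(t)(\varphi)-C\|\varphi\|_{C^2}\alpha_k(t)$ is nonincreasing in $t$. Apply Helly's theorem to a countable dense family of such $\varphi$. This gives a subsequence with $\mu_k(t)\rightharpoonup\mu_t$ for every $t$. Property (a) of Definition~\ref{def:sol} follows from \eqref{eq:lsc} and the assumptions on the initial data.

Let $\varphi_R$ be smooth, vanish on $B_R$, equal $1$ outside $B_{2R}$, and satisfy $0\le\varphi_R\le1$ and $|\nabla\varphi_R|\le C/R$. Summing \eqref{eq:S2} gives
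\[
\limsup_{k\to\infty}\mu_k(t)(\varphi_R)\le\mu_0(\varphi_R)+CL\sqrt T/R .
\]
So no mass escapes to infinity, and $\mu_k(t)(\R^n)\to\mu_t(\R^n)$.

Let $\bar\mu=\mu_t\d t$. By dominated convergence, $\mu_k(t)\d t\rightharpoonup\bar\mu$. By \eqref{eq:sums}, we may assume that
\begin{equation}\label{eq:Hg}
v_k\,\mu_k(t)\d t\rightharpoonup H\bar\mu,\qquad |v_k|\,\mu_k(t)\d t\rightharpoonup g\bar\mu,\qquad\text{with }H,g\in L^2(\bar\mu).
\end{equation}

\subsection{The mean curvature}

By Lemma~\ref{lem:cons}, the pair $(\mu_k(t),v_k(t))$ satisfies \eqref{eq:defect} with $\delta_k(t)=Cr^m/\tau$ on $[t_m,t_{m+1})$. By \eqref{eq:sums}, $\delta_k\to0$ in $L^1(0,T)$, and after passing to a subsequence also almost everywhere. By Fatou's lemma, $\liminf_kA_k(t)<\infty$ for a.e.\ $t$.

Call $t$ \emph{good} if $\delta_k(t)\to0$ and $\liminf_kA_k(t)<\infty$. At a good time, Proposition~\ref{prop:comp} applies to every subsequence along which $A_k(t)$ is bounded. So $\mu_t$ is rectifiable, its density is as stated in (b), and it has a mean curvature $H_t$ with $\int|H_t|^2\d\mu_t\le\liminf_kA_k(t)$. The tangent projection $P(x,t)$ is Borel in $(x,t)$, since it is a limit of normalized second moments of $\mu_t$ in small balls.

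We claim that $H_t=H(\cdot,t)$ for a.e.\ $t$. Fix $\xi\in C_c^1(\R^n;\R^n)$ and put
\[
p_k(t)=\int P_k:D\xi\d\mu_k(t)-\int P:D\xi\d\mu_t .
\]
These functions are uniformly bounded. For each $M$, Proposition~\ref{prop:comp} gives $p_k1_{\{A_k\le M\}}\to0$ almost everywhere, while $|\{A_k>M\}|\le L/M$. Hence $p_k\to0$ in $L^1(0,T)$. Comparing \eqref{eq:defect} with \eqref{eq:Hg}, we find $\int P:D\xi\d\mu_t=-\int H\cdot\xi\d\mu_t$ for a.e.\ $t$. A countable dense family of fields $\xi$ proves the claim.

Finally, \eqref{eq:energy} follows by summing \eqref{eq:S1} and using Fatou's lemma. This proves (b).

\subsection{Brakke's inequality}

By approximation we may assume $\varphi\in C_c^2$. Put
\[
\mathscr B_k(t)=\int\big(v_k\cdot P_k^\perp\nabla\varphi-\varphi|v_k|^2\big)\d\mu_k(t),\qquad
\mathscr B(t)=\int\big(H^\perp\cdot\nabla\varphi-\varphi|H|^2\big)\d\mu_t,
\]
with $\varphi=\varphi(\cdot,t)$. Apply \eqref{eq:S2} to $\varphi(\cdot,t_{m+1})$ and sum over $m$. Replacing $t_{m+1}$ by $t\in[t_m,t_{m+1})$ in the integrands causes a total error $O(\tau)$. Hence
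\[
\mu_k(t)(\varphi(\cdot,t))\Big|_{t=s_1}^{t=s_2}\le\int_{I_k}\big(\mu_k(t)(\partial_t\varphi)+\mathscr B_k(t)\big)\d t+o(1),
\]
where $I_k=[\tau\lfloor s_1/\tau\rfloor,\tau\lfloor s_2/\tau\rfloor]$.

Fix $\lambda>0$. Since $\mathscr B_k\le C_\varphi\sqrt{A_k}$, the functions $\mathscr B_k-\lambda A_k$ are uniformly bounded from above. At a good time they tend to $-\infty$ along any subsequence with $A_k(t)\to\infty$. Along subsequences with $A_k(t)$ bounded, \eqref{eq:usc} applies. Thus $\limsup_k(\mathscr B_k(t)-\lambda A_k(t))\le\mathscr B(t)$ for a.e.\ $t$. Fatou's lemma and \eqref{eq:sums} give
\[
\limsup_{k\to\infty}\int_{I_k}\mathscr B_k\d t\le\int_{s_1}^{s_2}\mathscr B\d t+\lambda L .
\]
The other terms converge. Letting $\lambda\to0$ proves (c).

\subsection{The motion of the phases}

Let $\zeta\in C_c^1(\R^n\times(0,T))$. Then
\[
\iint\chi_{k,i}\,\partial_t\zeta\d x\d t=-\sum_m\int\zeta(\cdot,t_{m+1})(\chi_i^{m+1}-\chi_i^m)\d x .
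\]
Apply \eqref{eq:S3} to $|\zeta(\cdot,t_{m+1})|$ and use \eqref{eq:sums} and \eqref{eq:Hg}. This gives $|\iint\chi_i\,\partial_t\zeta|\le C\int|\zeta|g\d\bar\mu$. Also $|\nabla\chi_i(t)|\le\mu_t$. So $\chi_i$ has locally bounded variation in space-time, and its derivative $D\chi_i=(\nabla\chi_i,\partial_t\chi_i)$ satisfies $|D\chi_i|\ll\bar\mu$.

Let $\mathbf b=(H^\perp,1)$ and $\Lambda(\varphi)=\int\mathbf b\cdot\nabla_{x,t}\varphi\d\bar\mu$. By \eqref{eq:Brakke}, $\Lambda(\varphi)\ge0$ for $0\le\varphi\in C_c^1(\R^n\times(0,T))$. Hence $\Lambda$ is a Radon measure. Let $F$ be any $C^1$ function on space-time, and evaluate $\Lambda$ on $\varphi\,s\arctan(F/s)$. As $s\to0$, this function tends to zero uniformly, and its gradient tends boundedly to $\varphi1_{\{F=0\}}\nabla_{x,t}F$. Therefore
\[
\int_{\{F=0\}}\varphi\,\mathbf b\cdot\nabla_{x,t}F\d\bar\mu=0\qquad\forall\,\varphi\in C_c^1(\R^n\times(0,T)).
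\]
So $\mathbf b$ is tangent, $\bar\mu$-almost everywhere, to any given $C^1$ hypersurface.

By De Giorgi's structure theorem, $|D\chi_i|$ is concentrated on countably many $C^1$ hypersurfaces, and $D\chi_i$ is normal to them. Since $|D\chi_i|\ll\bar\mu$, we obtain $\mathbf b\cdot D\chi_i=0$. This says $\partial_t\chi_i+H^\perp\cdot\nabla\chi_i=0$. For a.e.\ $t$, the tangent planes of $\mu_t$ and $\partial^*\Omega_i(t)$ agree almost everywhere on the latter set. So $H^\perp$ may be replaced by $H$. This proves (d), and Theorem~\ref{thm:main} follows.\qed

\subsection{Proof of Corollary~\ref{cor}}

(i) We use the weak--strong uniqueness theorem of Fischer, Hensel, Laux and Simon \cite[Theorem 19]{FHLS}. It states that a varifold--BV solution in the plane, starting with multiplicity one from the initial value of a strong solution $\bar\chi$, has the same phases as $\bar\chi$ while $\bar\chi$ exists. So every limit has $\chi=\bar\chi$.

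By (d), the normal component of $H$ on $\Gamma[\bar\chi(t)]$ is the classical velocity. Then \eqref{eq:energy} and the classical energy identity give $\mu_t(\R^2)\le\mu[\bar\chi(t)](\R^2)$. With (a), $\mu_t=\mu[\bar\chi(t)]$. The limit is unique, so the whole sequence converges. The lengths are nonincreasing up to $o(1)$ and have a continuous limit, so they converge uniformly.

(ii) We argue as in \cite{ST24}. For $0<t<s\le T$, Huisken's monotonicity formula for Brakke flows (see \cite[Chapter 3]{To19}) gives
\[
(4\pi(s-t))^{-d/2}\int e^{-|y-x|^2/4(s-t)}\d\mu_t(y)\le(4\pi s)^{-d/2}\int e^{-|y-x|^2/4s}\d\mu_0(y).
\]
Let $s\downarrow t$. It follows that the density of $\mu_t$ is less than $2$ wherever $\mu_t$ has a tangent plane. By (b), for a.e.\ $t$ the measure $\mu_t$ has density one and is concentrated on $\Gamma[\chi(t)]$. With (a), $\mu_t=\mu[\chi(t)]$.\qed

\appendix

\section{Proof of Lemma~\ref{lem:convex}}\label{app:convex}

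The variational problem below is the dual problem for projections in the convex order, studied by Gozlan and Juillet \cite{GJ20}. See also \cite{Ga26}.

Let $B$ be the closed ball of radius $\rho$ about the origin. For a convex $\rho$-Lipschitz function $\Phi$ on $\R^d$, let $\Phi^*$ be its Legendre transform, and let
\[
\mathcal M\Phi(x)=\min_y\big(\Phi(y)+\tfrac12|x-y|^2\big).
\]
The Moreau envelope $\mathcal M\Phi$ is convex and $C^{1,1}$, with $0\le D^2\mathcal M\Phi\le I$. Its gradient $p=\nabla\mathcal M\Phi(x)$ is characterized by $p\in\partial\Phi(x-p)$. In particular $p\in B$, and the minimum is attained at $y=x-p$.

Among such $\Phi$, minimize
\[
\mathcal F(\Phi)=\int_S\mathcal M\Phi\d x+\int_B\Phi^*\d p .
\]
Since $|S|=|B|$, adding a constant does not change $\mathcal F$. So we may assume $\Phi(0)=0$, and then $\Phi^*\ge0$. Also $\mathcal F(\rho|\cdot|)<\infty$. The Arzel\`a--Ascoli theorem and Fatou's lemma give a minimizer $\Phi$. Put $\psi=\mathcal M\Phi$ and $y(x)=x-\nabla\psi(x)$. Let $S_0$ be the set of $x\in S$ such that $\Phi$ is differentiable at $y(x)$.

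Let $x\in S\setminus S_0$ and $p=\nabla\psi(x)$. There is $p'\ne p$ in $\partial\Phi(y(x))$. By the characterization of the gradient,
\[
\nabla\psi(x+s(p'-p))=p+s(p'-p)\qquad(0\le s\le1).
\]
So $D^2\psi(x)$ has the eigenvalue $1$ if it exists. Hence $\Delta\psi\ge1$ a.e.\ on $S\setminus S_0$.

To treat $S_0$, let $0\le f\in C(B)$ and $s>0$, and define
\[
\Phi_s(y)=\max_{p\in B}\big(y\cdot p-\Phi^*(p)-sf(p)\big).
\]
This function is convex and $\rho$-Lipschitz, with $\Phi_s\le\Phi$ and $\Phi_s^*\le\Phi^*+sf$ on $B$. Using $y(x)$ as a competitor in $\mathcal M\Phi_s(x)$, we deduce from $\mathcal F(\Phi)\le\mathcal F(\Phi_s)$ that
\[
\int_S(\Phi-\Phi_s)(y(x))\d x\le s\int_Bf\d p .
\]
If $p_s$ attains the maximum in $\Phi_s(y(x))$, then $(\Phi-\Phi_s)(y(x))\ge sf(p_s)$. For $x\in S_0$, the maximizer at $s=0$ is unique and equals $\nabla\psi(x)$, so $p_s\to\nabla\psi(x)$ as $s\to0$. Fatou's lemma gives
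\[
\int_{S_0}f(\nabla\psi)\d x\le\int_Bf\d p .
\]
Thus every compact set $S'\subset S_0$ satisfies $|S'|\le|\nabla\psi(S')|\le\int_{S'}\det D^2\psi$. It follows that $\det D^2\psi\ge1$, and hence $\Delta\psi\ge1$, a.e.\ on $S_0$.\qed

\section{Examples of admissible postprocessing}\label{app:post}

\subsection{Local surgery}

Suppose that a modification changes the partition only in a compact subset of an open ball $B$ of radius at most $r$. Suppose also that it lowers the energy in $B$ from $\mu(B)$ to at most $(1-\kappa)\mu(B)$, with $\kappa\in(0,1)$. By Poincar\'e's inequality, the change in $L^1$ is at most $Cr\mu(B)$. Comparing $\varphi$ with its value at the centre of $B$ bounds the supremum in \eqref{eq:cost} by $2r\mu(B)$.

The cost is therefore at most $Cr/\kappa$ times the energy removed. The energy decreases at every step, so any number of such modifications has total cost at most $C(r/\kappa)\mu^0(\R^n)$. This is admissible if $r/\kappa\to0$. It covers the deletion of small grains, the splitting of unstable junctions and the cutting of thin necks, whenever these lower the local energy by the fraction $\kappa$.

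\subsection{Coarsening in the plane}

\begin{lemma}
Let $d=1$, let the tensions be equal, and let $\lambda>0$. A polyhedral partition of length at most $L$ can be replaced, at cost at most $CL\lambda$, by one of no greater length whose interface consists of at most $C(L/\lambda)^2$ segments.
\end{lemma}

\begin{proof}
By averaging over translations, choose a square grid of side $\lambda$ in general position whose lines cross $\Gamma$ at most $2L/\lambda$ times. In each square, take the components of the complement of $\Gamma$ that do not reach the boundary of the square. Give them, one after another, the label of a neighbour. This only removes interfaces. What remains in each square is a forest whose leaves are crossing points. So there are at most $CL/\lambda$ arcs between crossing points and branch points.

Map each of these arcs onto its chord, and relabel by winding numbers as in Section~\ref{sec:A}. The new interface lies in the union of the chords. This gives the bounds on the length and on the number of segments. Each chord lies in the same closed square as its arc, so the supremum in \eqref{eq:cost} is at most $\sqrt2\lambda L$.

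The squares with a crossing point have total area at most $CL\lambda$. In any other square, every horizontal line that meets the relabelled set also meets $\Gamma$ in that square. The relabelled area is thus at most $\lambda$ times the length of $\Gamma$ there. Hence the change in $L^1$ is at most $CL\lambda$.
\end{proof}

Apply the lemma at every step with $\lambda=o(\tau)$. The total cost is $O(L(T+1)\lambda/\tau)\to0$, so Theorem~\ref{thm:main} applies. All meshes after the first can then be chosen with $O(\lambda^{-2}+h^{-1})$ elements.

\begin{thebibliography}{99}
\bibitem{Al72} W.~K. Allard, On the first variation of a varifold, \emph{Ann. of Math.} 95 (1972), 417--491.
\bibitem{Al86} W.~K. Allard, An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled, \emph{Proc. Sympos. Pure Math.} 44 (1986), 1--28.
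\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.
\bibitem{Bai26} G. Bai, Stabilization and optimal $L^2$ convergence of Dziuk's method with piecewise linear parametric finite elements for curve-shortening flow, arXiv:2607.26290.
\bibitem{BL24} G. Bai and B. Li, A new approach to the analysis of parametric finite element approximations to mean curvature flow, \emph{Found. Comput. Math.} 24 (2024), 1673--1737.
\bibitem{BCG17} A. Braides, S. Conti and A. Garroni, Density of polyhedral partitions, \emph{Calc. Var. Partial Differential Equations} 56 (2017), article 28.
\bibitem{Br78} K.~A. Brakke, \emph{The Motion of a Surface by Its Mean Curvature}, Princeton University Press, 1978.
\bibitem{Br92} K.~A. Brakke, The Surface Evolver, \emph{Experiment. Math.} 1 (1992), 141--165.
\bibitem{DS26} D. De Gennaro and S. Stuvard, The Brakke-BV structure of flat flows, arXiv:2610.15511.
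\bibitem{DDG18} G. De Philippis, A. De Rosa and F. Ghiraldin, Rectifiability of varifolds with locally bounded first variation with respect to anisotropic surface energies, \emph{Comm. Pure Appl. Math.} 71 (2018), 1123--1148.
\bibitem{DGPR26} G. De Philippis, L. Gennaioli, A. Pigati and F. Rindler, Scale-invariant bounds on thin sets for measures satisfying a first-order PDE and the anisotropic Michael--Simon inequality, arXiv:2609.34573.
\bibitem{DP26} G. De Philippis and A. Pigati, Michael--Simon inequality for anisotropic energies close to the area via multilinear Kakeya-type bounds, arXiv:2601.10647.
\bibitem{Dz91} G. Dziuk, An algorithm for evolutionary surfaces, \emph{Numer. Math.} 58 (1991), 603--611.
\bibitem{Dz94} G. Dziuk, Convergence of a semi-discrete scheme for the curve shortening flow, \emph{Math. Models Methods Appl. Sci.} 4 (1994), 589--606.
\bibitem{FHLS} J. Fischer, S. Hensel, T. Laux and T.~M. Simon, The local structure of the energy landscape in multiphase mean curvature flow: Weak-strong uniqueness and stability of evolutions, arXiv:2003.05478.
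\bibitem{Ga26} A. G\'asp\'ar, Solution of Laczkovich's Lipschitz mapping problem, arXiv:2610.38834.
\bibitem{GJ20} N. Gozlan and N. Juillet, On a mixture of Brenier and Strassen theorems, \emph{Proc. London Math. Soc.} 120 (2020), 434--463.
\bibitem{Il94} T. Ilmanen, Elliptic regularization and partial regularity for motion by mean curvature, \emph{Mem. Amer. Math. Soc.} 108 (1994), no.~520.
\bibitem{KT17} L. Kim and Y. Tonegawa, On the mean curvature flow of grain boundaries, \emph{Ann. Inst. Fourier} 67 (2017), 43--142.
\bibitem{KLL19} B. Kov\'acs, B. Li and C. Lubich, A convergent evolving finite element algorithm for mean curvature flow of closed surfaces, \emph{Numer. Math.} 143 (2019), 797--853.
\bibitem{LO16} T. Laux and F. Otto, Convergence of the thresholding scheme for multi-phase mean-curvature flow, \emph{Calc. Var. Partial Differential Equations} 55 (2016), article 129.
\bibitem{LT26} T. Laux and K. Takasao, Convergence of a vector-valued Allen--Cahn system to Brakke's multiphase mean curvature flow, arXiv:2608.26842.
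\bibitem{LMMS11} E.~A. Lazar, J.~K. Mason, R.~D. MacPherson and D.~J. Srolovitz, A more accurate three-dimensional grain growth algorithm, \emph{Acta Mater.} 59 (2011), 6837--6847.
\bibitem{Li20} B. Li, Convergence of Dziuk's linearly implicit parametric finite element method for curve shortening flow, \emph{SIAM J. Numer. Anal.} 58 (2020), 2315--2333.
\bibitem{Li21} B. Li, Convergence of Dziuk's semidiscrete finite element method for mean curvature flow of closed surfaces with high-order finite elements, \emph{SIAM J. Numer. Anal.} 59 (2021), 1592--1617.
\bibitem{YLi26a} Y. Li, Convergence of the original BGN method for mean curvature flow, arXiv:2609.25402.
\bibitem{YLi26b} Y. Li, Convergence of isoparametric BGN methods for mean curvature flow of closed surfaces with high-order finite elements, arXiv:2610.08972.
\bibitem{MR08} L. Mugnai and M. R\"oger, The Allen--Cahn action functional in higher dimensions, \emph{Interfaces Free Bound.} 10 (2008), 45--78.
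\bibitem{PS21} P. Pozzi and B. Stinner, On motion by curvature of a network with a triple junction, \emph{SMAI J. Comput. Math.} 7 (2021), 27--55.
\bibitem{Rao26} Q. Rao, Tangential stability and fully discrete convergence of the classical BGN scheme for curve shortening flow, arXiv:2609.21868.
\bibitem{St70} E.~M. Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.
\bibitem{ST24} S. Stuvard and Y. Tonegawa, On the existence of canonical multi-phase Brakke flows, \emph{Adv. Calc. Var.} 17 (2024), 33--78.
\bibitem{To19} Y. Tonegawa, \emph{Brakke's Mean Curvature Flow: An Introduction}, Springer, 2019.
\bibitem{Ve13} R. Verf\"urth, \emph{A Posteriori Error Estimation Techniques for Finite Element Methods}, Oxford University Press, 2013.
\bibitem{YC21} C. Ye and J. Cui, Convergence of Dziuk's fully discrete linearly implicit scheme for curve shortening flow, \emph{SIAM J. Numer. Anal.} 59 (2021), 2823--2842.
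\bibitem{ZGZJ16} Q. Zhou, E. Grinspun, D. Zorin and A. Jacobson, Mesh arrangements for solid geometry, \emph{ACM Trans. Graph.} 35 (2016), article 39.
\end{thebibliography}

\end{document}
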